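\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\KK{\mathcal{K}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Random straight polyomino tilings]{Random straight polyomino tilings:\\ columnar order and the failure of the Gaussian picture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study uniformly random tilings by horizontal $k\times1$ and vertical $1\times q$ bars. Domino tilings are critical, with a Gaussian height function, and simulations have suggested that longer bars behave similarly. We prove that when $k$ is large compared with $q$, the tiling is ordered instead: translation symmetry is broken, correlations decay exponentially, and the height function is localized. For bars of any common length $k\geq3$, we prove that the two-component height function cannot satisfy, uniformly over regions, the mean and variance estimates of a Gaussian free field. The proofs use a decomposition of tilings into nested frames and the tree-like geometry of the tiling group.
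\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Domino tilings of large regions are understood in great detail. The formulas of Kasteleyn \cite{Kas} and of Temperley and Fisher \cite{TF} count the tilings of a rectangle, and the same determinantal structure shows that correlations decay as a power of the distance. Kenyon \cite{Ken} proved that, for suitable boundary conditions, the height function converges to the Gaussian free field. In this sense the model is critical.

No such structure is known for longer bars, and published exact formulas concern strips. Aggarwal and Ram \cite{AR} found the generating function for tilings by bars of length $k$ in strips of height less than $2k$. Aggarwal, Koley and Ram \cite{AKR} reached height $2k$ by separating the tilings in which the central line is a fault from those in which it is not. In the plane, the bounds of Gagunashvili and Priezzhev \cite{GP} and of Dhar and Rajesh \cite{DR} show that the entropy per site is asymptotic to $k^{-2}\log k$. Kenyon and Kenyon \cite{KK}, building on Conway and Lagarias \cite{CL} and Thurston \cite{Th}, attached a group-valued height function to tilings by a horizontal and a vertical bar of arbitrary lengths.

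What is believed about a typical tiling comes from numerical work. For trominoes, Ghosh, Dhar and Jacobsen \cite{GDJ} observed power-law correlations, logarithmic growth of a two-component height function, and a central charge close to $2$. These are the signs of a two-component Gaussian free field. Rigorous results on related models require vacancies: Disertori and Giuliani \cite{DG} proved nematic order for long rods at intermediate density, and Hadas and Peled \cite{HP} proved columnar order for $2\times2$ squares at high fugacity. He \cite[Sec.~1.3]{He} lists the nature of the densest phase of rods among the open problems.

Fix $k,q\geq2$. A \emph{tiling} will mean a tiling by horizontal bars of length $k$ and vertical bars of length $q$, of width one and with corners in $\ZZ^2$. Let
\[
G=\langle a,b\mid a^k=b^q=1\rangle,
\]
and write $|g|$ for word length. The \emph{height function} $h$ of a tiling takes values in $G$. Along the sides of the tiles, it is multiplied on the right by $a$ at each step to the right and by $b$ at each step up. The boundary word of each tile is trivial, so in a simply connected region $h$ is determined at all lattice points by its value at one of them.

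\begin{problem}
Describe a uniformly random tiling of a large rectangle. In particular, decide whether it is critical, as it is for dominoes.
\end{problem}

Call the strips $\RR\times[jq,(j+1)q]$, $j\in\ZZ$, \emph{rows}, and call a vertical bar \emph{aligned} if it lies in a row. Let $\Lambda_{W,H}=[-Wk,Wk]\times[-Hq,Hq]$, and let $\lambda>1$ be the root of $\lambda^k=\lambda^{k-1}+1$. Our main theorem answers the question when $k$ is large compared with $q$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for $q\geq2$ and $k\geq C^q$. As $H\to\infty$ with $W\geq kH$, the uniform measure on tilings of $\Lambda_{W,H}$ converges locally to a measure $\nu$ that is invariant under translations by $\ZZ\times q\ZZ$.
\begin{enumerate}
\item Under $\nu$, each unit square is covered by an aligned vertical bar with probability $(1+o(1))/\log k$, and by a vertical bar that is not aligned with probability $O(k^{-1/2})$. In particular, the $q$ vertical translates of $\nu$ are distinct Gibbs measures.
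\item If $A$ depends only on the tiles meeting $[-r,r]^2$, and the local event $B$ depends only on tiles disjoint from $[-r-d,r+d]^2$, then
\[
|\nu(A\cap B)-\nu(A)\nu(B)|\leq C_k(r+1)e^{-c_kd}.
\]
\item For all $z,z'\in\ZZ^2$ and $r\geq0$, we have $\nu\bigl(|h(z)^{-1}h(z')|>r\bigr)\leq C_ke^{-c_kr}$.
\item For $W\geq kH$, the number $t$ of tilings of $\Lambda=\Lambda_{W,H}$ satisfies
\[
\frac{q}{|\Lambda|}\log t=\log\lambda+O(k^{-8/5}).
\]
\end{enumerate}
Here $|\Lambda|$ is the area, $C_k,c_k>0$ depend only on $k$, and the terms $o(1)$ and $O(\cdot)$ refer to $k\to\infty$, uniformly in $q$.
\end{theorem}

Since $\log\lambda\sim(\log k)/k$, part (4) says that independently tiled rows account for almost all of the entropy. We know of no earlier determination of the phase of a uniform bar tiling other than the domino model.

\begin{example}\label{ex:small}
Tile a rectangle of width $k$ and height $2q$ from the bottom with $c$ horizontal bars, then $k$ vertical bars side by side, then $q-c$ horizontal bars, where $0<c<q$. This is the smallest way to break the boundary between two rows. For $q=k$ these are the narrowest tilings without a central fault in \cite{AKR}. If the rows are tiled independently, Lemma~\ref{lem:row} shows that there are on average about $(q-1)/k$ ways, per area $kq$, to create such a defect by sliding the vertical bars upward. For $q=k$ this number is not small, and our proof of Theorem~\ref{thm:main} does not apply.
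\end{example}

Our second theorem concerns equal lengths $q=k\geq3$. Put $\omega=e^{2\pi i/k}$, and let $G$ act on $\CC$ by $a(\xi)=1+\omega\xi$ and $b(\xi)=-1+\omega\xi$. Normalize the height by $h(x_0,y_0)=a^{x_0}b^{y_0}$ at one boundary point, and let $\phi(z)$ be the image of $0$ under $h(z)$. Along the side of a tile, a step from $(x,y)$ to the right adds $\omega^{x+y}$ to $\phi$, and a step up subtracts it. For $k=3$ this is the two-component height of \cite{GDJ}, up to a constant factor and a bounded deterministic term.

A \emph{region} is a finite union of unit squares bounded by a simple closed curve. A tileable region is \emph{flat} if the heights on its boundary lie within distance $k+1$ of one element of $G$. For $n$ a multiple of $2kN$, the \emph{notched square} $R_{N,n}$ is obtained from $[0,n]^2$ by moving each column $[jn/N,jn/N+1]\times[0,n]$, $0<j<N$, up by one unit. It can be tiled by vertical bars. On its boundary, $\phi$ differs by a bounded amount from $\tau Nx/n$, where $\tau=2(\omega-1)$.

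\begin{definition}\label{def:law}
The \emph{logarithmic law} holds with coefficient $\kappa$ if there is a constant $M$ such that a uniformly random tiling of $R$ satisfies
\[
|\EE\phi(z)-\ell(z)|\leq M,\qquad
\bigl|\Var\re(\theta\phi(z))-\kappa\log(2+\dist(z,\partial R))\bigr|\leq M
\]
for all $\theta\in\CC$ with $|\theta|=1$, in both of the following cases.
\begin{enumerate}
\item[(a)] $R$ is flat, $z$ is any lattice point of $R$, and $\ell$ is the value of $\phi$ at any boundary point.
\item[(b)] $R=R_{N,n}$ with $n$ sufficiently large in terms of $N$, the point $z=(x,y)$ lies in $[n/4,3n/4]^2$, and $\ell(z)=\tau Nx/n$.
\end{enumerate}
\end{definition}

These are the first two moments, at a single point, of a Gaussian free field with the given boundary values. Isotropy is dictated by symmetry, because translating a region by one unit multiplies the increments of $\phi$ by $\omega$.

\begin{theorem}\label{thm:gauss}
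Let $q=k\geq3$. The logarithmic law does not hold with any coefficient $\kappa>0$.
\end{theorem}

So the Gaussian description fails in this uniform form for every $k\geq3$, including trominoes. The theorem does not say which of the estimates fails, and it does not exclude logarithmic growth in the plain square alone. We have not been able to determine the phase for equal lengths, and that problem remains open.

Several ideas are borrowed. The tree-like structure behind Theorem~\ref{thm:gauss} comes from \cite{KK}, and its consequences for the transfer matrix were noted in \cite{GDJ}. Theorem~\ref{thm:main} is proved by a Peierls argument that shifts the interiors of contours, in the spirit of Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS}. We sum over clusters by the usual induction on trees (compare \cite{KP}), and we compare two tilings by van den Berg's disagreement method \cite{vdB}.

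Section~\ref{sec:equal} proves Theorem~\ref{thm:gauss} and is independent of the rest. Section~\ref{sec:frames} encodes a tiling by aligned rows and a family of nested defects. Section~\ref{sec:row} estimates the number of tilings of a single row, and Section~\ref{sec:clusters} uses these estimates to show that defects are rare. Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main}.

\section{Bars of equal length}\label{sec:equal}

In this section $q=k\geq3$. The only simple cycles in the Cayley graph of $G$ are the cosets of $\langle a\rangle$ and of $\langle b\rangle$. The commutator $\gamma=bab^{-1}a^{-1}$ acts on $\CC$ as translation by $\tau$. Consider the bi-infinite path through $1$ that spells $\cdots\gamma\gamma\gamma\cdots$, and let $A$ be the union of the cosets that contain an edge of this path. We need three properties of $A$.

First, the elements of $A$ send $0$ to points within bounded distance of the line $\RR\tau$. Second, each component of the complement of $A$ is adjacent to exactly one vertex of $A$. Otherwise there would be a simple cycle that uses an edge of one of the chosen cosets without being that coset. Third, with $h(0,0)=1$, all heights on the boundary of $R_{N,n}$ lie in $A$. Indeed, the top and the bottom spell $\gamma^{N-1}$ with extra turns around cosets of $\langle a\rangle$, and the vertical sides wind around $\langle b\rangle$ and $\gamma^{N-1}\langle b\rangle$.

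\begin{lemma}\label{lem:explore}
One can reveal some of the tiles of a uniformly random tiling of $R_{N,n}$ so that the following statements hold.
\begin{enumerate}
\item The heights on the boundary of each revealed tile lie within distance $k+1$ of $A$.
\item Given the revealed tiles, the rest of $R_{N,n}$ consists of flat regions that are tiled uniformly and independently.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose an unrevealed unit square has a side on $\partial R_{N,n}$ or on a revealed tile, and the height at an endpoint of that side lies in $A$. Reveal the tile covering the first such square in a fixed order, and repeat as long as possible. A tile has perimeter $2k+2$, which gives (1). Each decision depends only on tiles already revealed, so the remainder is conditionally uniform.

Let $R'$ be an edge-connected component of the remainder. The revealed tiles and the exterior of $R_{N,n}$ form an edge-connected set. Hence the complement of $R'$ is edge-connected, and $R'$ is a region. Since the process has stopped, no height on $\partial R'$ lies in $A$. In particular $\partial R'$ lies on revealed tiles. Its heights form a path in one component of the complement of $A$. By (1), they all lie within distance $k+1$ of the vertex of $A$ adjacent to that component. Thus $R'$ is flat.
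\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Suppose the law holds with $\kappa>0$. Take $R=R_{N,n}$ with $n$ large. All constants below may depend on $k$, $\kappa$ and $M$, but not on $N$ or $n$.

Let $z\in[n/4,3n/4]^2$ be a lattice point. Write $Y(z)$ for the conditional expectation of $\phi(z)$ given the revealed tiles, and $\rho(z)$ for the distance from $z$ to the union of these tiles and $\partial R$. If $\rho(z)=0$, then $\phi(z)$ has been revealed. Otherwise $z$ is interior to a flat region, to which case (a) of the law applies. In both cases, Lemma~\ref{lem:explore} shows that $Y(z)$ is within $O(1)$ of $\RR\tau$, and that the conditional variance of $\re(\theta\phi(z))$ is $\kappa\log(2+\rho(z))+O(1)$. By case (b) and the law of total variance,
\begin{equation}\label{eq:total}
\Var\re(\theta Y(z))=\kappa\,\EE\log\frac{n}{2+\rho(z)}+O(1)\qquad(|\theta|=1).
\end{equation}
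Choose $\theta$ with $\re(\theta\tau)=0$. The left side is then $O(1)$, so the expectation on the right is $O(1)$. That expectation does not depend on $\theta$. Applying \eqref{eq:total} again for all $\theta$ gives
\begin{equation}\label{eq:two}
\EE\log\frac{n}{2+\rho(z)}=O(1),\qquad \EE|Y(z)-\EE\phi(z)|^2=O(1).
\end{equation}

Let $z_0=(n/2,n/2)$. The logarithm in \eqref{eq:two} is nonnegative. By Markov's inequality, there is a constant $\delta\in(0,1/4)$ such that $\rho(z_0)>\delta n$ with probability at least $1/2$. Put $z_1=z_0+(\lfloor\delta n\rfloor,0)$. On this event $z_0$ and $z_1$ lie in the same flat region, so $|Y(z_0)-Y(z_1)|\leq2M$. By \eqref{eq:two} and Chebyshev's inequality, with probability at least $3/4$ both $Y(z_0)$ and $Y(z_1)$ are within $O(1)$ of their means. The two events intersect, and therefore
\[
|\EE\phi(z_1)-\EE\phi(z_0)|=O(1).
\]
By case (b), this difference is at least $|\tau|N\lfloor\delta n\rfloor/n-2M$. This is a contradiction for large $N$.
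\end{proof}

\section{Frames and defects}\label{sec:frames}

From now on $\Lambda$ denotes $\Lambda_{W,H}$ or a translate of it by a vector in $\ZZ\times q\ZZ$, and $T$ is a tiling of $\Lambda$. A \emph{cell} is a lattice rectangle of width $k$ and height $q$. A \emph{block} is a cell tiled by horizontal bars. Every tiling of a rectangle of height $q$ is a sequence of vertical bars and blocks.

\subsection{Frames}
Draw the vertical sides of all tiles of $T$. In each horizontal bar, also draw the \emph{rung} joining the midpoints of its short sides. A \emph{frame} is a connected component of the resulting plane graph, and its \emph{bars} are the horizontal bars whose rungs it contains. The vertical lines of a frame $F$ all have the same abscissa modulo $k$. The lines with that abscissa modulo $k$ divide the plane into the \emph{columns} of $F$.

\begin{lemma}\label{lem:faces}
Each face $Q$ of a frame $F$ has a residue $\beta(Q)$ modulo $q$ with the following properties.
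\begin{enumerate}
\item A vertical bar in $Q$ with a long side on $F$ starts at a height congruent to $\beta(Q)$.
\item Each column of $F$ is partitioned into bars of $F$ and cells. Each of these cells lies in a single face $Q$ and starts at a height congruent to $\beta(Q)$.
\item If $Q$ is bounded, then a vertical side of a cell of $Q$ either joins it to another cell of $Q$ without running along $F$, or lies on $F$ and is the long side of a vertical bar in that cell.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign to each end of a maximal vertical line segment of $F$ its own height. Assign to the upper side of a rung the height of the top of its bar, and to the lower side the height of the bottom.

Since $F$ is connected, the boundary of $Q$ is traced by one closed walk, which meets such ends and sides of rungs in turn. Between two consecutive ones, it follows one side of a vertical line. Apart from a half unit next to each rung, this stretch is lined by whole vertical bars: a horizontal bar would contribute a rung, and by maximality no vertical bar overhangs an end. The only exception is the outer side of a vertical side of $\Lambda$, whose length is also a multiple of $q$. Hence all heights met by the walk are congruent modulo $q$. Call their residue $\beta(Q)$. This proves (1).

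The bars of $F$ cut a column into rectangles, each lying in one face and bounded by sides of bars that border that face. This proves (2). A vertical line of $F$ cannot end in the interior of a side of a cell of $Q$, since the walk would meet that end at the wrong height. So the side either lies on $F$ or has its interior disjoint from $F$, and (3) follows from (1) and (2).
\end{proof}

Let $\beta(F)$ be the residue of the unbounded face of $F$, and define $c(Q)\in\{0,\ldots,q-1\}$ by $c(Q)\equiv\beta(Q)-\beta(F)$. Write $Q_F(X)$ for the face of $F$ containing $X$, where $X$ is another frame or the interior of a vertical bar.

\begin{lemma}\label{lem:sum}
Every vertical bar $t$ starts at a height congruent to $\sum_Fc(Q_F(t))$ modulo $q$. Every frame $F$ satisfies $\beta(F)\equiv\sum_{F'\neq F}c(Q_{F'}(F))$.
\end{lemma}
\begin{proof}
Let $d(t)$ and $d(F)$ be the differences between the two sides of these congruences. If $t$ has a long side on $F$, then $Q_{F'}(t)=Q_{F'}(F)$ for all $F'\neq F$, so $d(t)\equiv d(F)$ by Lemma~\ref{lem:faces}(1). The frame containing the left side of $\Lambda$ has $d\equiv0$. Any other frame has a vertical bar immediately to the left of its leftmost line, and the other long side of that bar lies on a frame reaching further left. The lemma follows by induction.
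\end{proof}

\subsection{Lowering a defect}
Fix a frame $F$. Its \emph{grid} consists of the cells in its columns that start at heights congruent to $\beta(F)$. Moving each cell of each face $Q$ down by $c(Q)$ sends distinct cells to distinct grid cells. Label a grid cell $c(Q)$ if it is the image of a cell of $Q$, and $0$ if it is not an image. A \emph{run} is a maximal vertical sequence of grid cells with positive labels, and the grid cell directly above it is its \emph{cap}.

The cells do not overlap before they are moved. Hence the labels weakly increase up a run, and a cap is never an image. Before the move, a cell can overlap only its image and, if its label is positive, the grid cell above that. It follows that the rectangle formed by a run and its cap consists, in $T$, of the cells that move to the run together with $q$ bars of $F$.

Call a face $Q$ \emph{raised} if it contains a cell and $c(Q)>0$. Take the vertical sides of its cells that lie on $F$ and the horizontal sides that lie along bars of $F$, and move them down by $c(Q)$. The resulting set of grid edges is the \emph{outline} of $Q$. It is connected, because it is traced by the boundary walk of $Q$.

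\begin{definition}
A \emph{defect} $\Gamma$ is a maximal set of raised faces of one frame whose outlines have a connected union. This union is the outline of $\Gamma$. Each run belongs to a single defect, and the \emph{support} of $\Gamma$ is the union of its runs and their caps. To \emph{lower} $\Gamma$ is to move the tiles in the cells of each of its faces $Q$ down by $c(Q)$ and to put a block in each cap.
\end{definition}

The support is a union of tiles, and lowering produces a tiling that differs from $T$ only there. The operation can be undone if the labels are known.

The \emph{segments} of $\Gamma$ are its caps, together with the maximal horizontal sequences of cells of its runs that are not separated by the outline. Their lengths are multiples of $k$. Let $s(\Gamma)$ be the number of segments, let $v(\Gamma)$ be the number of segments of length exactly $k$, and put
\[
|\Gamma|=s(\Gamma)+q\,v(\Gamma).
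\]
Because of the caps, $\Gamma$ has at most $v(\Gamma)$ runs, and so its width is at most $kv(\Gamma)$. Moreover $v(\Gamma)\geq2$: if there is only one run, then its cells and its cap are all segments of length $k$.

We say that $\Gamma$ \emph{encloses} $\Gamma'$ if the frame of $\Gamma'$ lies in a face of $\Gamma$. A defect is \emph{outermost} if none encloses it. Suppose all defects are lowered in turn, from the outside in. By Lemma~\ref{lem:sum}, when a defect is reached, its grid has been carried into line with the rows. Its outline and labels in this position form its \emph{pattern}. From now on, supports and segments refer to this position, which for an outermost defect is the original one. A \emph{place} is a row together with an integer abscissa. The places at the ends of the segments are the \emph{marks} of the defect. A place is a \emph{cut} of a tiling if no tile crosses it.

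\begin{lemma}\label{lem:nest}
\leavevmode
\begin{enumerate}
\item Two segments in the same row overlap only if one defect encloses the other, and then the segment of the enclosed defect is properly contained in the other segment. In any set of defects, the part of a segment not covered by smaller segments has total length a positive multiple of $k$.
\item Let $\KK$ be a set of defects that contains every defect enclosing one of its members. Let $T_\KK$ be obtained by lowering the members of $\KK$ from the outside in. Then $T$ is determined by $T_\KK$ and the patterns of $\KK$. Every mark of $\KK$ is a cut of $T_\KK$, and every vertical bar of $T_\KK$ outside the supports of the other defects is aligned.
\end{enumerate}
\end{lemma}
\begin{proof}
Distinct defects of one frame have non-overlapping supports. Distinct frames $F,F'$ are disjoint connected sets, so each lies in a single face of the other, and at most one of these two faces is bounded. In $T$, the support of a defect consists of bars of its frame and cells of its own faces, which are bounded. Hence two supports overlap only if one defect encloses the other.

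Suppose that $\Gamma$, with frame $F$, encloses $\Gamma'$, with frame $F'$. The support of $\Gamma'$ lies in the cells of one face of $\Gamma$, and its interior misses $F$. It contains no vertical bar with a side on $F$, since such a bar lies in the unbounded face of $F'$. By Lemma~\ref{lem:faces}(3), each segment of $\Gamma$ other than a cap begins with such a bar. Lowering carries enclosed supports along rigidly with the tiles, so these relations persist. Thus each segment of $\Gamma'$ lies in a segment of $\Gamma$ and avoids its first unit of length. Since all lengths are multiples of $k$, this proves (1).

For (2), the patterns determine the enclosure relation, by (1), and the lowerings can be undone from the inside out. The marks of $\Gamma$ are cuts just after $\Gamma$ is lowered. They remain cuts, because no support lowered later has such a mark in its interior. The last assertion follows from Lemma~\ref{lem:sum}.
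\end{proof}

\begin{lemma}\label{lem:count}
At most $256^s32^{qv}$ patterns with $s(\Gamma)=s$ and $v(\Gamma)=v$ have a mark at a given place.
\end{lemma}
\begin{proof}
The place fixes the grid, and its lower endpoint is a vertex of the outline. The outline has at most $2s$ vertical edges. At a horizontal edge of the outline inside a run, the label strictly increases, since the two cells were separated by a bar. So each run has at most $q$ horizontal edges of the outline, and there are at most $qv$ in all. A connected set of at most $r$ edges is traced by a walk of $2r$ steps from any of its vertices. Hence there are at most $16^{2s+qv}$ outlines.

Read the horizontal edges column by column, from bottom to top, and record the label just above each. The result is a concatenation of at most $v$ increasing sequences in $\{1,\ldots,q-1\}$, each followed by $0$. There are at most $2^{qv}$ such words, and the word determines the labels.
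\end{proof}

\section{Tilings of a single row}\label{sec:row}

Put $p=\lambda^{-k}$. Then $1-p=\lambda^{-1}$ and $p=(1-p)^k$, so $p\sim(\log k)/k$. Let $u(n)$ be $\lambda^{-n}$ times the number of tilings of a rectangle of width $n$ and height $q$. These tilings correspond to compositions of $n$ with parts in $\{1,k\}$. Therefore $u(n)$ is the probability that a walk from $0$ visits $n$, when its steps are $1$ with probability $1-p$ and $k$ with probability $p$. In a uniform tiling of this rectangle, the probability of prescribed cuts that divide it into lengths $n_0,\ldots,n_r$ is
\begin{equation}\label{eq:cuts}
\frac{u(n_0)\cdots u(n_r)}{u(n)}.
\end{equation}
Set $L=k\lceil\log^{10}k\rceil$.

\begin{lemma}\label{lem:row}
We have $u(n)u(n')\leq u(n+n')\leq1$ and $u(k)=2p$. As $k\to\infty$,
\begin{enumerate}
\item $u(jk)=o(1)$ uniformly in $j\geq1$;
\item $u(n)=(1+o(1))/\log k$ uniformly in $n\geq L$.
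\end{enumerate}
\end{lemma}
\begin{proof}
The first assertions are immediate. For the others we use the fact that an integer random variable $X$ with a log-concave law satisfies $\max_t\PP(X=t)=O((\Var X)^{-1/2})$ \cite{BMM}. Such a law is unimodal, so the total variation distance satisfies
\begin{equation}\label{eq:tv}
d_{\rm TV}(X,X+d)=O\bigl(d/\sqrt{\Var X}\bigr)\qquad(d\geq0).
\end{equation}
This applies to negative binomial variables.

(1) Divide the walk into stages, each ending after $k$ further unit steps, and let $X_i$ count the long steps in stage $i$. The $X_i$ are independent and negative binomial, with mean and variance asymptotic to $\log k$. Stage $i$ ends at $kY_i$, where $Y_i=i+X_1+\cdots+X_i$. Let $g(j)$ be the probability that $Y_i=j$ for some $i\geq1$. The walk can reach $jk$ only by long steps from $0$ or from the end of a stage, so
\[
u(jk)\leq p+\frac{\sup g}{1-p}.
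\]
Fix an integer $m$. For large $k$ we have $\PP(X_i\geq m)\geq1/2$, so any $m$ consecutive integers contain on average at most two of the $Y_i$. Applying \eqref{eq:tv} to $X_1$ shows that $g$ varies by $O(m/\sqrt{\log k})$ on these integers. Hence $\sup g\leq2/m+O(m/\sqrt{\log k})$. Since $m$ is arbitrary, (1) follows.

(2) Let $j=\lceil\log^5k\rceil$, and let $S$ be the position just after the $j$th long step. Then $S-jk$ is negative binomial, $\Var S=j(1-p)/p^2$, and $\EE S\leq2jk$. Extend $u$ by zero to negative integers. For every $n'$, the difference $u(n')-\EE u(n'-S)$ lies between $0$ and $\PP(S>n')$. Thus, for $n\geq L$ and $0\leq d<k$,
\[
|u(n)-u(n-d)|\leq d_{\rm TV}(S,S+d)+\PP(S>L-k)=O(\log^{-3/2}k).
\]
The walk either visits $n$ or jumps over it, so $u(n)+p\sum_{d=1}^{k-1}u(n-d)=1$. It follows that $(1+(k-1)p)\,u(n)=1+O(\log^{-1/2}k)$, which proves (2).
\end{proof}

\section{Clusters of defects}\label{sec:clusters}

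Fix $\varepsilon>0$ by $256e^4\varepsilon^{9/10}=1/2$. For the rest of the paper, assume that $W\geq kH$ and $k\geq C^q$, with $C$ a sufficiently large absolute constant. Define the weight of a pattern by
\[
w(\Gamma)=\varepsilon^{s(\Gamma)}k^{-0.95\,v(\Gamma)}.
\]
For a set $\KK$ of patterns, put $w(\KK)=\prod_{\Gamma\in\KK}w(\Gamma)$, $v(\KK)=\sum_{\Gamma\in\KK}v(\Gamma)$ and $|\KK|=\sum_{\Gamma\in\KK}|\Gamma|$.

Two patterns are \emph{linked} if they have marks in the same row at distance at most $4L$. A \emph{linked family} is a finite set of patterns that is connected under this relation. Its horizontal extent is at most $5Lv(\KK)$, and it is \emph{central} if this extent meets the middle half of the width of $\Lambda$. The \emph{clusters} of $T$ are the maximal linked families among its defects. A cluster is \emph{outer} if it contains an outermost defect.

\begin{lemma}\label{lem:closed}
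An outer cluster contains every defect that encloses one of its members.
\end{lemma}
\begin{proof}
Let $\Gamma$ and $\Gamma'$ be linked through marks $e$ and $e'$. Suppose that $\Gamma''\neq\Gamma$ encloses $\Gamma'$ but not $\Gamma$. By Lemma~\ref{lem:nest}(1), some segment of $\Gamma''$ contains $e'$ and does not have $e$ in its interior. It therefore has an end between $e$ and $e'$, inclusive, so $\Gamma''$ is linked to $\Gamma'$. Now use induction along a chain of links starting from an outermost defect.
\end{proof}

\begin{proposition}\label{prop:peierls}
Let $\KK$ be a set of patterns. In a uniformly random tiling of $\Lambda$, the probability that $\KK$ occurs as a union of central outer clusters is at most $w(\KK)$.
\end{proposition}
\begin{proof}
Assume that the event can occur. In each row, call the intervals between consecutive marks of $\KK$ \emph{gaps}. A gap is \emph{long} if its length exceeds $4L$, and \emph{short} otherwise. The long gaps separate the marks into groups. For each group, let $I$ be the part of the row in $\Lambda$ within distance $L+k$ of the interval spanned by the group. These rectangles do not overlap.

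Call a rectangle $I$ in a row \emph{clean} if the tiles contained in it fill a rectangle of height $q$ that misses less than $k$ at each end of $I$, and nothing at a side of $\Lambda$. This smaller rectangle is the \emph{window}.

Let $T$ belong to the event. No segment of a defect outside $\KK$ overlaps any $I$. Indeed, such a segment would either end within $4L$ of a mark of $\KK$ or have a mark of $\KK$ in its interior. The first possibility contradicts the maximality of clusters, and the second contradicts Lemma~\ref{lem:closed}. By Lemma~\ref{lem:nest}(2), the map $T\mapsto T_\KK$ is therefore an injection into the set of tilings in which every $I$ is clean and every mark of $\KK$ is a cut. It suffices to bound the probability of this set.

Condition on the tiles that are not contained in any $I$. They determine whether the rectangles are clean. If so, they determine the windows, which are then tiled uniformly and independently. By \eqref{eq:cuts}, the conditional probability that all marks are cuts is the product of
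\begin{itemize}
\item a factor $u(n)$ for each short gap, where $n$ is its length;
\item a factor $u(n')u(n'')/u(n)$ for each window, where $n$ is its length and $n',n''$ are the lengths before its first mark and after its last mark.
\end{itemize}
Every window has $n\geq L$. If $n',n''\geq L$, its factor is at most $\varepsilon$ by Lemma~\ref{lem:row}(2). Otherwise it has a mark within $L$ of a side of $\Lambda$, and its factor is at most $2\log k$. There are at most $4H$ such exceptional windows. If there is one, then a central cluster has extent at least $Wk/3$, so $v(\KK)\geq Hk^2/(15L)$ and
\[
(2\varepsilon^{-1}\log k)^{4H}\leq e^{v(\KK)}.
\]
Thus, at the cost of a factor $e^{v(\KK)}$, we may count every window as contributing $\varepsilon$.

Assign each gap that lies in a segment to the smallest segment containing it. By Lemma~\ref{lem:nest}(1), the gaps assigned to a segment have total length $jk$ for some $j\geq1$. If they are all short, Lemma~\ref{lem:row} shows that the product of their factors is at most
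\begin{equation}\label{eq:own}
u(jk)\leq\varepsilon.
\end{equation}
For a segment of length $k$, this product is $u(k)=2p$. If one of the gaps is long, we give the segment the factor $\varepsilon$ of the window immediately to its right. No factor is used twice, and the unused factors are at most $1$. The probability is therefore at most
\[
\prod_{\Gamma\in\KK}\varepsilon^{s(\Gamma)}(2ep/\varepsilon)^{v(\Gamma)}\leq w(\KK).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sum}
The sum of $w(\KK)^{9/10}e^{3|\KK|}$ over all linked families with a mark at a given place is at most $2k^{-8/5}$.
\end{proposition}
\begin{proof}
Choose $C$ so that $(32e^4)^qk^{-0.855}\leq k^{-4/5}$. By Lemma~\ref{lem:count}, the patterns with a mark at a given place satisfy
\begin{equation}\label{eq:single}
\sum_\Gamma w(\Gamma)^{9/10}e^{4|\Gamma|}\leq\sum_{s\geq1}2^{-s}\sum_{v\geq2}k^{-4v/5}\leq2k^{-8/5}.
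\end{equation}
Every linked family has a spanning tree rooted at a pattern with the given mark. We show, by induction on $d$, that the families having such a tree of depth at most $d$ obey the bound. The case $d=0$ follows from \eqref{eq:single}. For a root $\Gamma$, at most $18Ls(\Gamma)$ places lie within $4L$ of one of its marks in the same row, and each subtree has its root marked at one of them. By induction, the sum over all sets of subtrees is at most
\[
\exp\bigl(18Ls(\Gamma)\cdot2k^{-8/5}\bigr)\leq e^{|\Gamma|}.
\]
Summing over $\Gamma$ with \eqref{eq:single} completes the induction.
\end{proof}

\section{Comparison of two tilings and proof of the main theorem}\label{sec:final}

Let $D=\lceil k^{11/10}\rceil$. Divide all rows, at the same abscissas, into \emph{sites} of length $D$. We regard the sites as the vertices of a square grid with the supremum metric. The \emph{box} of a linked family $\KK$ is the smallest rectangle of sites containing its supports. It has at most $|\KK|$ sites in each direction. If $|\KK|=r$ and the box contains a given site, then $\KK$ has a mark at one of at most $4r^2(D+1)$ places. Proposition~\ref{prop:sum} therefore gives, for every site $S$,
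\begin{equation}\label{eq:site}
\sum_{\KK:\ S\subseteq{\rm box}(\KK)}w(\KK)^{9/10}e^{2|\KK|}\leq\sum_{r\geq1}4r^2(D+1)e^{-r}\cdot2k^{-8/5}=O(k^{-1/2}).
\end{equation}
We consider only sites of $\Lambda$ in the middle third of its width, so that every family in this sum is central. If a site lies in no box of an outer cluster, then all tiles overlapping it lie in its row, and it is clean in the sense of the proof of Proposition~\ref{prop:peierls}.

Now let $T$ and $T'$ be independent uniform tilings of two rectangles $\Lambda$ and $\Lambda'$, each satisfying our standing assumptions. A site is \emph{good} if it lies in no box of an outer cluster of either tiling and contains a cut common to both. Otherwise it is \emph{bad}.

\begin{lemma}\label{lem:path}
Let $S$ be a site. Suppose all sites within distance $d$ of $S$ lie in both rectangles, in the middle third of each. The probability that a path of bad sites, with diagonal steps allowed, leads from $S$ to distance $d$ is at most $e^{-d}$.
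\end{lemma}
\begin{proof}
An \emph{obstacle} is an outer cluster of $T$, an outer cluster of $T'$, or a site that is clean in both tilings and has no common cut. Give a cluster $\KK$ size $|\KK|$ and cost $w(\KK)^{9/10}$. Give a site size $1$ and cost $k^{-1}$, and let it be its own box. Every bad site lies in the box of an obstacle.

We first show that $j$ specified sites are all obstacles with probability at most $k^{-10j}$. Condition on the tiles of both tilings that are not contained in these sites, and suppose the sites are clean. Their windows are tiled independently. In each site choose at least $\log^4k$ test places, at distance at least $2L$ from one another and from the ends. Reveal both tilings from the left, up to their first cuts at or after one test place. By \eqref{eq:cuts} and Lemma~\ref{lem:row}(2), the next test place is a common cut with conditional probability at least $1/(2\log^2k)$. So a site has no common cut with conditional probability at most $k^{-10}$.

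Now specify finitely many distinct possible obstacles, all clusters among them being central. By Proposition~\ref{prop:peierls} and the independence of $T$ and $T'$, the clusters all occur with probability at most the product $P_1$ of their weights. The sites all occur with probability at most $P_2=k^{-10j}$. Since $\min(P_1,P_2)\leq P_1^{9/10}P_2^{1/10}$, the probability that all the obstacles occur is at most the product of their costs.

A bad path yields a sequence of distinct obstacles of total size at least $d$, whose clusters are central, such that the first box contains $S$ and consecutive boxes touch. At most $(r+2)^2\leq4e^r$ sites lie in or touch a box of size $r$. By \eqref{eq:site}, the sum of ${\rm cost}\cdot e^{2\,{\rm size}}$ over the possible obstacles whose box contains a given site is at most some $\delta=O(k^{-1/2})$. Summing over the obstacles one at a time bounds the probability by
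\[
e^{-d}\sum_{j\geq1}(4\delta)^j\leq e^{-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Convergence and part \textup{(2)}.} Fix $r$ and $d$, and take $\Lambda$ and $\Lambda'$ large enough that Lemma~\ref{lem:path} applies throughout $[-r-d,r+d]^2$. Let $U$ be the smallest set that is a union of tiles in both tilings and contains all their tiles meeting $[-r,r]^2$. Let $\mathcal E$ be the event that $U\subseteq[-r-d,r+d]^2$.

No tile of either tiling crosses the top or bottom of a good site, and these two sides are joined by a common cut. Hence a circuit of good sites surrounding $[-r-1,r+1]^2$, in which consecutive sites share a side, contains a surrounding curve that no tile crosses. Such a curve confines $U$. If there is no such circuit inside $[-r-d,r+d]^2$, then by planar duality a path of bad sites crosses the annulus of sites between the two squares. Lemma~\ref{lem:path} gives
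\[
\PP(\mathcal E^c)\leq C_k(r+1)e^{-c_kd}.
\]

Exchanging the two tilings on $U$ leaves $U$ unchanged, so it is a measure-preserving involution of $\mathcal E$. For $A$ and $B$ as in the theorem, it follows that
\[
|\PP(T\in A)-\PP(T'\in A)|\leq\PP(\mathcal E^c),\qquad
|\PP(T\in A\cap B)-\PP(T'\in A)\PP(T\in B)|\leq\PP(\mathcal E^c).
\]
The first inequality shows that the uniform measures converge to a limit $\nu$. As a limit of uniform measures, $\nu$ is a Gibbs measure. Taking $\Lambda'$ to be the translate of $\Lambda$ by $(1,0)$ or $(0,q)$ proves the stated invariance. The second inequality gives (2).

\emph{Part \textup{(1)}.} Position the sites so that the given unit square is in the middle of a site $S$. By Proposition~\ref{prop:peierls} and \eqref{eq:site}, except with probability $O(k^{-1/2})$, the site $S$ lies in no box of an outer cluster. In that case $S$ is clean, and every vertical bar overlapping it is aligned. Given that $S$ is clean, and given the tiles not contained in it, the square is covered by an aligned vertical bar with probability
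\[
\frac{u(n')\lambda^{-1}u(n'')}{u(n'+n''+1)}=\frac{1+o(1)}{\log k},
\]
since the lengths $n',n''$ on its two sides exceed $L$. This proves both estimates. They distinguish the $q$ vertical translates of $\nu$.

\emph{Part \textup{(3)}.} Normalize $h=1$ at a corner of $\Lambda$, and lower all defects of $T$. In the resulting tiling every vertical bar is aligned, so all heights lie in the finite set $\langle a\rangle\langle b\rangle\langle a\rangle$.

A single lowering changes the tiling only in a connected support. Fill in the holes of this support. The boundary of the filled set is connected, and it consists of sides of tiles both before and after the lowering. Any path along sides of tiles can be rerouted along this boundary. Hence heights outside the filled set do not change. Each filled support lies in the box of an outer cluster. Therefore the heights of $T$ in the interior of a good site belong to $\langle a\rangle\langle b\rangle\langle a\rangle$.

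By Lemma~\ref{lem:path}, for large $\Lambda$ there is a good site within $d$ sites of $z$ except with probability $e^{-d}$. Heights at adjacent lattice points are at distance at most $k+1$ in $G$. So $|h(z)|$ has an exponential tail, and the same holds for $|h(z')|$. Passing to the limit gives (3).

\emph{Part \textup{(4)}.} Tiling the $2H$ rows separately gives $t\geq\lambda^{|\Lambda|/q}u(2Wk)^{2H}$. Since $W\geq k$, the lower bound follows from Lemma~\ref{lem:row}(2).

For the upper bound, let $\KK$ be the set of all defects of $T$. The tiling is determined by the patterns of $\KK$ and by $T_\KK$, in which all vertical bars are aligned and all marks are cuts. The number of such tilings $T_\KK$ is $\lambda^{|\Lambda|/q}$ times the product of $u(n)$ over the pieces into which the marks divide the rows. The argument for \eqref{eq:own}, now applied to every segment, bounds this product by $w(\KK)$. There are $O(|\Lambda|/q)$ places, so \eqref{eq:single} gives
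\[
t\leq\lambda^{|\Lambda|/q}\prod_\Gamma\bigl(1+w(\Gamma)\bigr)\leq\lambda^{|\Lambda|/q}\exp\bigl(O(k^{-8/5}|\Lambda|/q)\bigr).\qedhere
\]
\end{proof}

\end{document}
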